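\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\tp}{\operatorname{tp}}

\title{On perfect and cyclic difference families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A perfect difference family with $t$ blocks of size $k$ consists of $t$ sets of $k$ integers whose positive differences cover $1,\dots,\binom{k}{2}t$ exactly once. The existence problem is solved for $k=3,4$, and comparing average lengths rules out $k\geq 6$. We settle the remaining block size for all large $t$: a family with $k=5$ exists if and only if $t$ is even. The same method shows that, for every $k$, cyclic Steiner systems $S(2,k,v)$ exist for all large $v$ satisfying the necessary congruence. We also determine the maximum size of a $(v,k,1)$ optical orthogonal code for all large $v$.
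\end{abstract}

\section{Introduction}\label{sec:intro}
A \emph{$k$-ruler} is a set $B$ of $k$ integers, called \emph{marks}, whose $\binom{k}{2}$ pairwise distances are distinct. These distances are the \emph{lengths} of $B$, and we denote their set by $\Delta B$. A \emph{perfect difference family} with $t$ blocks of size $k$ is a collection of $k$-rulers $B_1,\dots,B_t$ such that $\Delta B_1,\dots,\Delta B_t$ partition $[\binom{k}{2}t]$. The question of their existence arose in the 1970s from the spacing of antennas in radio astronomy~\cite{BKT,BBR}. By a classical result of Skolem~\cite{Skolem}, a family with $k=3$ exists exactly when $t\equiv 0,1\pmod 4$. For $k=4$, Bermond~\cite{Bermond} conjectured existence for every $t\geq 4$. This was verified up to $t=1000$ by Ge, Miao and Sun~\cite{GMS}, and recently proved by Liu, Feng, Wang and Zhang~\cite{LFWZ}.

For $k\geq 6$, on the other hand, there are no perfect difference families~\cite{BKT}. The obstruction is an average length argument. For example, if $x_1<\dots<x_6$, then the nine lengths $x_j-x_i$ with $j-i\leq 2$ have the same sum as the three with $j-i\geq 4$. But any $9t$ numbers in $[15t]$ add up to at least $(81t^2+9t)/2$, while any $3t$ of them add up to at most $(81t^2+3t)/2$.

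This leaves $k=5$, where the same argument only just fails: it compares $(49t^2+7t)/2$ with $(51t^2+3t)/2$. A $5$-ruler has $0$, $4$ or $6$ odd lengths, so $t$ must be even. There is no family for $t=2,4$. To our knowledge, the only known families are those with $t=6,8,10$ and the sparse infinite sequences obtained by recursive constructions, see~\cite{GMS,Laufer,Mathon}. Our main result shows that parity is the only obstruction for large $t$, even if a small fraction of the lengths is forbidden.

\begin{theorem}\label{main}
There is a constant $\eta>0$ such that the following holds for all large $N$. A set $U\subseteq[N]$ with $|U|\geq(1-\eta)N$ can be partitioned into length sets of $5$-rulers if and only if $10$ divides $|U|$ and the sum of $U$ is even. In particular, for large $t$, a perfect difference family with $t$ blocks of size $5$ exists if and only if $t$ is even.
\end{theorem}

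Theorem~\ref{main} has two immediate consequences for large $t$. A collection of $t$ rulers with disjoint length sets is known as a \emph{difference triangle set}, and its largest length is its \emph{scope}~\cite{Klove,Shearer}. For $5$-rulers, the minimum scope is $10t$ if $t$ is even and $10t+1$ if $t$ is odd; in the latter case take $U=[10t+1]\setminus\{10t\}$. Also, the windmill formed by $t$ copies of $K_5$ sharing a vertex is graceful if and only if $t$ is even. Indeed, its graceful labelings give perfect difference families, and a family gives a labeling once every ruler is translated to start at $0$.

We also treat the cyclic version of the problem. A Steiner system $S(2,k,v)$ is a decomposition of $K_v$ into copies of $K_k$, and it is \emph{cyclic} if it is invariant under a cyclic permutation of all $v$ vertices. This requires $v\equiv 1$ or $k\pmod{k(k-1)}$, see~\cite{AB}. The existence problem was solved by Peltesohn~\cite{Peltesohn} for $k=3$, and by Zhang, Feng and Wang~\cite{ZFW} for $k=4$. For $k\geq 5$, we know only of results for special orders, such as Wilson's theorem for large primes~\cite{Wilson}.

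\begin{theorem}\label{cyclic}
For every $k\geq 3$, a cyclic Steiner system $S(2,k,v)$ exists for all sufficiently large $v\equiv 1$ or $k\pmod{k(k-1)}$.
\end{theorem}

A \emph{$k$-ruler modulo $v$} is a $k$-subset of $\mathbb{Z}_v$ with $k(k-1)$ distinct nonzero differences. Its lengths are the cyclic distances between its marks, and they lie in $[\lfloor (v-1)/2\rfloor]$. A \emph{$(v,k,1)$ optical orthogonal code} is a collection of such rulers with disjoint length sets. Chung, Salehi and Wei~\cite{CSW} introduced these codes and found their maximum size for $k=3$.

\begin{theorem}\label{codes}
For every $k\geq 3$ and all sufficiently large $v$, the maximum size of a $(v,k,1)$ optical orthogonal code is $\lfloor\frac{v-1}{k(k-1)}\rfloor$, with one exception. If $k$ is odd, $v\equiv 2\pmod{k(k-1)}$ and $v\equiv 4$ or $6\pmod 8$, then it is one less.
\end{theorem}

Our starting point is the method of Nie, Surya and Zeng~\cite{NSZ} for packing convex geometric graphs. They use rotations to compress a fractional packing problem into a linear program with one equation for each edge length. They show that this program is feasible when the graph passes an average length test, and round with R\"odl Nibble, leaving $o(n^2)$ edges uncovered. A difference family is a $0/1$ solution of a program of the same kind. To reach such a solution we need two more things. One is a fractional solution that survives the deletion of any small set of lengths, which is the main difficulty for $5$-rulers. The other is a way to cover the lengths missed by the nibble.

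For the latter we use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS}, in the distributive form due to Montgomery~\cite{Montgomery}. Our switchers are relatives of the transformers of Barber, K\"uhn, Lo and Osthus~\cite{BKLO}, and related absorbers in groups appear in the work of M\"uyesser and Pokrovskiy~\cite{MP}. Repairing a fractional solution by averaging small signed configurations is a technique from design theory, see~\cite{GKLO}. The digit expansion in Section~\ref{sec:main} is a continuous form of the product construction by additive sequences of permutations~\cite{KT}.

In Section~\ref{sec:frac} we prove Lemma~\ref{frac_lemma}, which turns suitable fractional solutions into exact ones. In Section~\ref{sec:main} we solve the linear program for $5$-rulers and deduce Theorem~\ref{main}. In Section~\ref{sec:cyclic} we prove Theorems~\ref{cyclic} and~\ref{codes}, and Section~\ref{sec:remark} collects some remarks and questions. Rounding of large quantities is ignored where it has no effect.

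\section{Fractional tilings by rulers}\label{sec:frac}
In this section $k\geq 3$ is fixed, $r=\binom{k}{2}$, and implicit constants depend only on $k$. We identify rulers that are translates of each other. Let $\cR_N$ be the family of $k$-rulers with all lengths in $[N]$, and let $\cC_v$ be the family of $k$-rulers modulo $v$. When dealing with $\cC_v$ we put $N=\lfloor(v-1)/2\rfloor$. Reduction modulo $v$ then embeds $\cR_N$ in $\cC_v$ and preserves lengths.

Let $\cF$ stand for either $\cR_N$ or $\cC_v$. An \emph{$\cF$-tiling} of $U\subseteq[N]$ is a collection of members of $\cF$ whose length sets partition $U$. We call $U$ \emph{admissible} if $r$ divides $|U|$ and, in case $k$ is odd, the sum of $U$ is even. A ruler with $a$ odd marks has $a(k-a)$ odd lengths. So every set with an $\cR_N$-tiling is admissible, and the same holds for $\cC_v$ when $v$ is even.

For a weighting $w:\cF\to\mathbb{R}$, the \emph{load} $w(d)$ is the total weight of the rulers having length $d$. Likewise $w(d,d')$ is the total weight of those having both $d$ and $d'$. We say that $\cF$ has \emph{spread fractional tilings} if for every $\gamma>0$ there are $c>0$ and nonnegative weightings $w$ such that, as $N\to\infty$,
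\begin{enumerate}
\item[(F1)] $w(d)\leq 1$ for all $d\in[N]$, and $\sum_d w(d)=(1-o(1))N$;
\item[(F2)] $\max_{d\neq d'}w(d,d')=o(1)$;
\item[(F3)] $w(B)\geq cN^{2-k}$ for every $B\in\cR_N$ with $\Delta B\subseteq[\gamma N,0.6N]$.
\end{enumerate}

\begin{lemma}\label{frac_lemma}
Suppose $\cF$ has spread fractional tilings. Then there is $\eta>0$ such that, for large $N$, every admissible $U\subseteq[N]$ with $|U|\geq(1-\eta)N$ has an $\cF$-tiling. If $\cF=\cC_v$ and both $k$ and $v$ are odd, the condition on the sum of $U$ can be dropped.
\end{lemma}

We use the fractional version of R\"odl Nibble, which is due to Kahn~\cite{Kahn}.

\begin{theorem}[R\"odl Nibble]\label{nibble}
For every $r\geq 2$ and $\epsilon>0$ there is $\delta>0$ with the following property. Give nonnegative weights to the edges of an $r$-uniform hypergraph, so that the edges through any vertex have total weight at most $1$, and the edges through any two vertices have total weight at most $\delta$. Then there is a matching whose size is at least $1-\epsilon$ times the total weight.
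\end{theorem}

Rulers avoiding a given set of lengths will be supplied by the next observation.

\begin{observation}\label{generic}
Let $\ell_1,\dots,\ell_m$ be nonconstant affine forms with integer coefficients, no two equal up to sign. Choose each variable independently and uniformly from a set of at least $N/100$ integers. If $|W|\leq N/(1000m)$ and $N$ is large in terms of $m$, then with probability at least $1/2$ the values $|\ell_i|$ are distinct, nonzero and outside $W$.
\end{observation}
\begin{proof}
A nonconstant form takes any given value with probability at most $100/N$. Hence the failure probability is at most $200m|W|/N+O(m^2/N)$.
\end{proof}

In all our applications $m$ is bounded in terms of $k$. We fix $0<\eta_0<1/100$, depending only on $k$, such that each application is valid whenever $|W|\leq\eta_0N$, and we call such sets $W$ \emph{small}. Lemma~\ref{frac_lemma} rests on the following two lemmas.

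\begin{lemma}\label{repair}
Suppose $\cF$ has spread fractional tilings. Then there is $\eta_1>0$ such that, for large $N$ and every $R\subseteq[N]$ with $|R|\leq\eta_1N$, some nonnegative weighting $w$ of $\cF$ has load $0$ on $R$ and load $1$ on $[N]\setminus R$. Moreover $\max_{d\neq d'}w(d,d')=o(1)$, uniformly in $R$.
\end{lemma}

\begin{lemma}\label{absorber}
For every $0<\alpha\leq\eta_0/4$ there is $\epsilon>0$ such that the following holds for large $N$. Given $W\subseteq[N]$ with $|W|\leq\eta_0N/2$, there is $A\subseteq[N]\setminus W$ with $|A|\leq\alpha N$ such that $A\cup L$ has an $\cR_N$-tiling whenever $L\subseteq[N]\setminus A$, $|L|\leq\epsilon N$ and $A\cup L$ is admissible.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{frac_lemma}]
Put $\eta=\min\{\eta_0,\eta_1\}/4$. Call the situation where $\cF=\cC_v$ and both $k$ and $v$ are odd the \emph{odd case}.

In the odd case we first set aside a ruler $B^*$ with $\Delta B^*\subseteq U$ whose lengths have odd sum. Take marks $0,z_2,\dots,z_k$ with $z_2,\dots,z_{k-1}\in[0.4N,0.7N]$ and $z_k\in[1.1N,1.2N]$. Their cyclic distances are their ordinary distances, except that $z_k$ is replaced by $v-z_k$. The ordinary distances have even sum, so the cyclic ones have odd sum. By Observation~\ref{generic}, we can make them distinct elements of $U$. Outside the odd case, read $\Delta B^*$ as the empty set.

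Let $W=([N]\setminus U)\cup\Delta B^*$, and let $A$ be given by Lemma~\ref{absorber} with $\alpha=\eta$. Apply Lemma~\ref{repair} to $R=W\cup A$. The resulting weighting has total weight $(N-|R|)/r$. So Theorem~\ref{nibble}, applied to the hypergraph of length sets, gives an $\cF$-tiling of all of $[N]\setminus R$ except a set $L$ of size $o(N)$.

The size of $A\cup L$ is divisible by $r$. Outside the odd case, $A\cup L$ is obtained from an admissible set by removing admissible sets. It is therefore admissible, and Lemma~\ref{absorber} completes the tiling. In the odd case, one of $A\cup L$ and $A\cup L\cup\Delta B^*$ is admissible. We tile that set by Lemma~\ref{absorber}, and add $B^*$ if its lengths are still uncovered.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{repair}]
Let $\gamma=\eta_0/3$, take $c$ and $w$ as in (F1)--(F3), and let $\eta_1\leq\eta_0/3$ be sufficiently small in terms of $c$ and $k$. Obtain $w_0$ from $w$ by giving weight $0$ to every ruler with a length in $R$. These rulers had total weight at most $|R|$. So the deficits $f_d=1-w_0(d)\in[0,1]$, for $d\notin R$, satisfy
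\begin{equation}\label{deficit}
\sum_{d\notin R}f_d\leq r|R|+o(N)\leq(r+1)\eta_1N.
\end{equation}

Fix $d\notin R$. We construct a signed weighting $\psi_d$ with load $1$ at $d$ and load $0$ elsewhere. Choose $\beta=\{b_1,\dots,b_k\}$ with $b_1=0$ and $b_2,\dots,b_k\in[N/20]$. Choose also $Z=\{z_3,\dots,z_k\}$ with $|z_i-d/2|\leq N/20$. All choices are uniform and independent. For each of the $r$ differences $u=b_i-b_j$ with $i>j$, put
\[B_1^u=\{0,d\}\cup Z,\quad B_2^u=\{u,u+d\}\cup Z,\quad B_3^u=\{0,u\}\cup Z,\quad B_4^u=\{d,u+d\}\cup Z.\]
Call the choice \emph{good} if $\beta$ and all these sets are $k$-rulers whose lengths avoid the small set $R\cup[\gamma N]\cup\{d\}$, apart from the one length $d$ in each $B_1^u$ and $B_2^u$. Within each set, the other differences are nonconstant forms in the $b_i$ and $z_i$, no two equal up to sign. By Observation~\ref{generic}, applied to the list of all these forms with repetitions up to sign deleted, at least half of the choices are good. All lengths other than $d$ are at most $0.6N$.

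In the formal sum $B_1^u+B_2^u-B_3^u-B_4^u$, every length involving a mark of $Z$ cancels. What remains is load $2$ at $d$ and load $-2$ at $|u|$. Hence
\[\frac1r\Big(\beta+\frac12\sum_u\big(B_1^u+B_2^u-B_3^u-B_4^u\big)\Big)\]
has load $1$ at $d$ and load $0$ elsewhere. Let $\psi_d$ be its average over the good choices.

Each of $\beta$, $B_3^u$, $B_4^u$ is a translate of a given ruler with probability $O(N^{1-k})$. For $B_1^u$ and $B_2^u$ this probability is $O(N^{2-k})$, and it is zero unless the given ruler has length $d$. Conditioning on a good choice at most doubles these bounds.

Now consider $w_1=w_0+\sum_{d\notin R}f_d\psi_d$, which has the required loads. Only rulers of the form $B_3^u$ or $B_4^u$ lose weight, and by \eqref{deficit} each loses $O(\eta_1N^{2-k})$. Their lengths lie in $[\gamma N,0.6N]\setminus R$, so they have $w_0$-weight at least $cN^{2-k}$. Thus $w_1\geq 0$. Finally, $w_1-w_0$ is supported on $\cR_N$ and is $O(N^{2-k})$ on each ruler. Only $O(N^{k-3})$ members of $\cR_N$ have two prescribed lengths. Hence $w_1(d,d')\leq w(d,d')+O(1/N)=o(1)$.
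\end{proof}

For Lemma~\ref{absorber} we need the template of Montgomery~\cite[Lemma 10.7]{Montgomery}.

\begin{lemma}\label{template}
For every large $m$ there is a bipartite graph of maximum degree at most $40$, with classes $X$ and $Y\cup Z$, where $Y,Z$ are disjoint, $|X|=3m$ and $|Y|=|Z|=2m$, having the following property. For every $Z'\subset Z$ of size $m$, there is a perfect matching between $X$ and $Y\cup Z'$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{absorber}]
In this proof, \emph{tileable} means having an $\cR_N$-tiling. We build $A$ in many steps, and a length is \emph{fresh} if it is neither in $W$ nor chosen earlier. At most $\alpha N$ lengths will be chosen, so the lengths that are not fresh always form a small set.

The \emph{type} $\tp(S)$ of a set of lengths is the pair consisting of $|S|$ and the number of odd elements of $S$. For $a=0,1,2$, a ruler of \emph{kind} $a$ is one with $a$ odd marks. Its length set has type $\tau_a=(r,a(k-a))$. Observation~\ref{generic} provides rulers of each kind with fresh lengths. Since $\gcd(k-1,2k-4)=\gcd(k-1,2)$, a set is admissible exactly when its type lies in the lattice $\Lambda$ generated by $\tau_0,\tau_1,\tau_2$.

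\medskip\noindent\emph{Step 1: switchers.} Let $d\neq d'$ be lengths of the same parity. We claim that there is a set $S$ of $O(1)$ fresh lengths, other than $d$ and $d'$, such that both $S\cup\{d\}$ and $S\cup\{d'\}$ are tileable.

Write $u=2u_0+e$, where $e\in\{0,1\}$ is the parity of $d$ and $u_0\in[N/20]$ is a variable. Put $h=(d-u)/2$ and $g=(d+u)/2$. Form a $(k-1)\times(k-1)$ array with a variable $z_{ij}\in[N/10]$ in each position except $(1,1)$. Let $P_i$ be its $i$th row and $Q_j$ its $j$th column, where position $(1,1)$ is filled with $g$ in $P_1$ and with $0$ in $Q_1$. Compare the collections
\[\big\{P_i\cup\{-h\},\ Q_i\cup\{h\}:i\in[k-1]\big\}\quad\text{and}\quad\big\{P_i\cup\{h\},\ Q_i\cup\{-h\}:i\in[k-1]\big\}.\]
Each of them has the following distances once:
\begin{itemize}
\item the distances inside every $P_i$ and every $Q_j$;
\item $|z_{ij}+h|$ and $|z_{ij}-h|$ for $(i,j)\neq(1,1)$;
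\item $|h|$.
\end{itemize}
Call this list $S_1$. The only other distance is $g+h=d$ in the first collection, and $g-h=u$ in the second. Repeat the construction for $d'$, with the same $u$ and a new array of variables, to obtain $h'$ and a list $S_2$.

The forms giving $S_1$, $S_2$ and $u$ are nonconstant, and no two are equal up to sign. Indeed, those involving a single variable $z_{ij}$ are $z_{ij}\pm h$, together with $z_{1j}-g$ in the first row and $z_{i1}$ in the first column. Here $h,-h,-g,0$ are distinct forms, since $g+h=d\neq 0$. The same holds for the second array. The forms involving two array variables involve different pairs, and the remaining forms are $h,h',u$. All values are at most $N$ in absolute value.

By Observation~\ref{generic}, we can make all these distances distinct, nonzero, fresh and different from $d,d'$. Let $S=S_1\cup\{u\}\cup S_2$. Then $S\cup\{d\}$ splits into the tileable sets $S_1\cup\{d\}$ and $S_2\cup\{u\}$. Similarly $S\cup\{d'\}$ splits into $S_1\cup\{u\}$ and $S_2\cup\{d'\}$.

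\medskip\noindent\emph{Step 2: absorbing one set.} Let $T$ be a set of previously chosen lengths of type $\tau_0$ or $\tau_1$. Take a ruler $B$ of the same kind with fresh lengths. Pair the elements of $T$ with those of $\Delta B$, respecting parity, and take a switcher for each pair. Let $A_T$ be the union of $\Delta B$ and these $r$ switchers. Then $A_T$ is tileable, by letting each switcher take its element of $\Delta B$. Also $A_T\cup T$ is tileable, by letting each switcher take its element of $T$ and using $B$ itself.

\medskip\noindent\emph{Step 3: absorbing half of a set.} Let $Z$ be a set of $2m$ previously chosen lengths of the same parity $j\in\{0,1\}$, with $m$ large. We claim that there is a set $A(Z)$ of $O(m)$ fresh lengths such that $A(Z)\cup Z'$ is tileable for every $Z'\subset Z$ of size $m$.

Take the graph of Lemma~\ref{template}, with $Y$ a set of $2m$ fresh lengths of parity $j$. For each $x\in X$, choose a set $T_x$ of $r-1$ fresh lengths such that adding a length of parity $j$ gives type $\tau_j$. For each edge $xy$ of the graph, construct $A_{T_x\cup\{y\}}$ as in Step 2. Let $A(Z)$ be the union of $Y$, the sets $T_x$ and the sets $A_{T_x\cup\{y\}}$. Given $Z'$, take a perfect matching between $X$ and $Y\cup Z'$. We tile $A_{T_x\cup\{y\}}\cup T_x\cup\{y\}$ for each edge $xy$ of the matching, and $A_{T_x\cup\{y\}}$ for every other edge. This proves the claim.

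\medskip\noindent\emph{Step 4: constructing $A$.} Put $\theta=\eta_0/(4r)$. For every $d\in[N]$ there are $\theta N$ rulers in $\cR_N$ with length $d$, whose other lengths are pairwise distinct and outside $W$. They are found one by one, by applying Observation~\ref{generic} to the marks $0,d,z_3,\dots,z_k$ with $z_i\in[N/3,2N/3]$.

Let $p>0$ be a constant, sufficiently small in terms of $\alpha$ and $k$. Select each element of $[N]\setminus W$ independently with probability $p$. By the Chernoff bound, there is an outcome $F$ with $|F|\leq 2pN$ such that, for every $d$, at least $p^{r-1}\theta N/2$ of the above rulers have all their other lengths in $F$. After adding at most two fresh lengths, we may assume that $|F|\leq 3pN$ and that $F$ has an even number of elements of each parity.

Fix $C\geq 1$, depending on $k$, such that every $(x,y)\in\Lambda$ can be written as $\sum_a t_a\tau_a$ with integers $|t_a|\leq C\max\{|x|,|y|\}$. Let $s=\lceil 3CpN\rceil$. Choose $2s$ \emph{spare} rulers of each of the three kinds, with fresh lengths. Let $Z$ consist of $F$ and the lengths of the spare rulers, and let $Z_0$ and $Z_1$ be its sets of even and odd elements. Both have even size, linear in $N$. Define
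\[A=Z\cup A(Z_0)\cup A(Z_1)\quad\text{and}\quad\epsilon=p^{r-1}\theta/(4r).\]
We have $|A|=O(pN)\leq\alpha N$. By Step 3, the set $A\setminus Z$ together with any subset of $Z$ of type $\frac12\tp(Z)$ is tileable. In particular,
\begin{equation}\label{half}
\tp(A\setminus Z)+\tfrac12\tp(Z)\in\Lambda.
\end{equation}

\medskip\noindent\emph{Step 5: tiling $A\cup L$.} Let $L$ be as in the statement. Cover its elements one at a time, by rulers whose other lengths are unused elements of $F$. This is possible because fewer than $r\epsilon N$ elements of $F$ are ever used, and each of them blocks at most one of the rulers available for a given $d$.

Let $F'\subseteq F$ be the set of unused elements. The uncovered set $(A\setminus F)\cup F'$ is admissible. Comparing its type with \eqref{half}, and noting that the spare rulers have types in $\Lambda$, we get $\frac12\tp(F)-\tp(F')\in\Lambda$. Write this vector as $\sum_a t_a\tau_a$ with $|t_a|\leq s$. Put $s-t_a$ spare rulers of kind $a$ into the tiling, for $a=0,1,2$. The part of $Z$ that is still uncovered has type
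\[\tp(F')+\sum_a(s+t_a)\tau_a=\tfrac12\tp(Z).\]
So it can be tiled together with $A\setminus Z$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:main}
In this section $k=5$. We first solve a continuous version of the linear program. For a finite measure $\mu$ on $\mathbb{R}^5$, let $\partial\mu$ be the sum, over the ten pairs $i<j$, of the images of $\mu$ under $x\mapsto|x_i-x_j|$. A measure of the form $\partial\mu$ is called \emph{realizable}. We write $\delta_s$ for the unit mass at $s$, and $I_s$ for Lebesgue measure on $[0,s]$.

\begin{lemma}\label{continuous}
Let $\phi$ be a measurable function on $[0,1]$ with $0\leq\phi(y)\leq y^{369}$. Then the measure on $[0,1]$ with density $1-\phi$ is realizable.
\end{lemma}

We postpone the proof of this lemma and derive the theorem from it.

\begin{proof}[Proof of Theorem~\ref{main}]
The conditions on $U$ say that it is admissible, so they are necessary. The sum of $[10t]$ is $5t(10t+1)$, which is even exactly when $t$ is even. By Lemma~\ref{frac_lemma}, it remains to show that $\cR_N$ has spread fractional tilings.

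Fix $\gamma>0$, which we may assume is less than $0.1$. Let $\nu$ be four-dimensional Lebesgue measure on
\[\{x\in\mathbb{R}^5: x_1=0,\ \gamma/2\leq|x_i-x_j|\leq 0.8\text{ for all }i<j\}.\]
Then $\partial\nu$ has a bounded density supported on $[\gamma/2,0.8]$. For some $c_0>0$, the density $\phi$ of $c_0\partial\nu$ therefore satisfies the hypothesis of Lemma~\ref{continuous}. Adding $c_0\nu$ to the measure from that lemma gives a measure $\mu\geq c_0\nu$ with $\partial\mu=I_1$. Its total mass is $1/10$, and by translating points we may assume that it is supported on $x_1=0$.

Put $M=\lceil\sqrt N\rceil$ and $N'=N-2M$. Sample $x$ from the probability measure $10\mu$. Independently, choose $\xi_1,\dots,\xi_5$ uniformly from $[M]$, and let
\[X_i=\lfloor N'x_i\rfloor+\xi_i.\]
Almost surely all distances $|X_i-X_j|$ are at most $N$. A zero or repeated distance forces one of $O(1)$ nontrivial linear equations in the $\xi_i$. So $X=\{X_1,\dots,X_5\}$ is a $5$-ruler with probability $1-O(1/M)$.

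For $d\in[N]$, let $\lambda(d)=\sum_{i<j}\Pr(|X_i-X_j|=d)$. The difference $\xi_i-\xi_j$ takes an integer value $y$ with probability $\kappa(y)=\max\{M-|y|,0\}/M^2$. As a function on $\mathbb{R}$, $\kappa$ is even, has integral $1$, and is $M^{-2}$-Lipschitz. We have
\[\lambda(d)=\sum_{i<j}\mathbb{E}\big[\kappa(d-D_{ij})+\kappa(d+D_{ij})\big],\quad\text{where } D_{ij}=\big|\lfloor N'x_i\rfloor-\lfloor N'x_j\rfloor\big|.\]
Replacing $D_{ij}$ by $N'|x_i-x_j|$ changes each term by at most $M^{-2}$, and only when the latter quantity is within $M+1$ of $\pm d$. The laws of the ten variables $N'|x_i-x_j|$ add up to $(10/N')I_{N'}$. Therefore
\[\lambda^*:=\max_d\lambda(d)\leq\frac{10}{N'}\big(1+O(1/M)\big)=\frac{10+o(1)}{N}.\]

For $B\in\cR_N$, define $w(B)=\Pr(X\text{ is a translate of }B)/\lambda^*$. All loads are at most $1$, and their sum is $(10-o(1))/\lambda^*\geq(1-o(1))N$. This is (F1).

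Given two different pairs of indices, the second contains an index $l$ missing from the first. Conditionally on everything except $\xi_l$, the second pair has distance $d'$ with probability at most $2/M$. Hence $w(d,d')\leq 18\lambda(d)/(M\lambda^*)\leq 18/M$, which is (F2).

Finally, let $B=\{b_1,\dots,b_5\}$ be a ruler with $b_1=0$ and $\Delta B\subseteq[\gamma N,0.6N]$. For any values of the $\xi_i$, the conditions $\lfloor N'x_i\rfloor=b_i+\xi_1-\xi_i$ for $i=2,\dots,5$ make $X$ a translate of $B$. They define a cube of volume $(N')^{-4}$, which lies in the support of $\nu$ for large $N$. So $w(B)\geq 10c_0N^{-4}/\lambda^*\geq c_0N^{-3}/2$, which is (F3).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{continuous}]
Realizable measures are closed under nonnegative combinations and dilations. We will first realize the uniform measure with a deficit near $0$, then exchange this deficit for an atom at $1$, and finally average over dilations.

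Let $a^{(1)},a^{(2)},\dots$ be independent, uniformly random rearrangements of $(0,0,1,2,2)$. For $i\neq j$, the difference $a^{(l)}_i-a^{(l)}_j$ is uniform on $\{-2,-1,0,1,2\}$. So the random vector $u=\sum_{l\geq 1}5^{-l}a^{(l)}$ has every difference $u_i-u_j$ uniform on $[-\frac12,\frac12]$.

For $b\in\mathbb{Z}^5$, consider the law of $b+u$. A pair with $|b_i-b_j|=\ell\geq 1$ contributes density $1$ on $[\ell-\frac12,\ell+\frac12]$, and a pair with $b_i=b_j$ contributes density $2$ on $[0,\frac12]$. The table below lists four vectors $b$, a weight for each, and the number of pairs at each distance $\ell$.
\[
\begin{array}{c|c|cccccc}
b&\text{weight}&\ell=0&1&2&3&4&5\\ \hline
(0,0,2,4,5)&3&1&1&3&1&2&2\\
(0,0,3,4,5)&6&1&2&1&2&2&2\\
(0,1,2,4,5)&2&0&3&2&2&2&1\\
(0,0,2,3,5)&1&1&1&3&3&0&2\\ \hline
\text{weighted total}&&10&22&22&22&22&22
\end{array}
\]
Thus $22I_{11/2}-2I_{1/2}$ is realizable. After dilating by $2/11$ and multiplying by a constant, we find that
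\begin{equation}\label{dip}
11I_1-I_{1/11}\quad\text{is realizable.}
\end{equation}

Next, choose $p_1,p_2,p_3\in\mathbb{R}^3$ of norm $1/2$ that form an equilateral triangle of side $1/11$. Let $\omega$ be uniform on the unit sphere. By Archimedes' theorem, $\langle\omega,p\rangle$ is uniform on $[-|p|,|p|]$ for every nonzero $p\in\mathbb{R}^3$. Consider the random vector
\[\big(-\tfrac12,\ \langle\omega,p_1\rangle,\ \langle\omega,p_2\rangle,\ \langle\omega,p_3\rangle,\ \tfrac12\big).\]
Its two outer coordinates are at distance $1$. The six distances between an outer and an inner coordinate are uniform on $[0,1]$. The three distances between inner coordinates are uniform on $[0,1/11]$. So its law realizes $\delta_1+6I_1+33I_{1/11}$. Adding $33$ times \eqref{dip} shows that $\delta_1+KI_1$ is realizable, where $K=369$.

Let $\mu_1$ realize this measure, and let $\mu_s$ be its image under dilation by $s\in(0,1]$. Then $\partial\mu_s=\delta_s+(K/s)I_s$. For any bounded measurable $\rho\geq 0$, the mixture $\int_0^1\rho(s)\mu_s\,ds$ therefore realizes the density
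\begin{equation}\label{mixture}
\rho(y)+K\int_y^1\frac{\rho(s)}{s}\,ds\qquad(0<y\leq 1).
\end{equation}
We choose
\[\rho=1-\phi-KG,\quad\text{where}\quad G(y)=y^K\int_y^1\frac{1-\phi(s)}{s^{K+1}}\,ds.\]
Since $0\leq KG(y)\leq 1-y^K$, we have $1\geq\rho(y)\geq y^K-\phi(y)\geq 0$. The function $G$ is locally absolutely continuous on $(0,1]$, with $G(1)=0$ and $G'(y)=-\rho(y)/y$ almost everywhere. So the integral in \eqref{mixture} equals $G(y)$, and the realized density is $\rho+KG=1-\phi$.
\end{proof}

\section{Proofs of Theorems~\ref{cyclic} and~\ref{codes}}\label{sec:cyclic}
Modulo $v$ all lengths behave alike, and the linear program is solved by constant weights. Recall that $N=\lfloor(v-1)/2\rfloor$ and $r=\binom k2$.

\begin{observation}\label{uniform}
For every $k\geq 3$, the family $\cC_v$ has spread fractional tilings.
\end{observation}
\begin{proof}
Give every ruler weight $(k-2)!/v^{k-2}$, so that (F3) holds. A ruler with length $d$ has exactly one translate of the form $\{0,d\}\cup Z$. Such a set fails to be a ruler only if the elements of $Z$ satisfy one of $O(1)$ nontrivial linear congruences, with coefficients of absolute value at most $2$. This happens for $O(v^{k-3})$ sets $Z$. So every load lies between $1-O(1/v)$ and $1$, which gives (F1). Only $O(v^{k-3})$ sets $Z$ produce a second prescribed length, which gives (F2).
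\end{proof}

\begin{proof}[Proof of Theorem~\ref{cyclic}]
If $v\equiv 1\pmod{k(k-1)}$, let $U=[N]$. If $v\equiv k\pmod{k(k-1)}$, let $H$ be the subgroup of order $k$ in $\mathbb{Z}_v$, and let $U$ consist of the lengths in $[N]$ that do not lie in $H$. The size of $U$ is $(v-1)/2$ or $(v-k)/2$ respectively, so it is divisible by $r$. In both cases $k$ is even or $v$ is odd, so no condition on the sum of $U$ is needed.

By Observation~\ref{uniform} and Lemma~\ref{frac_lemma}, $U$ has a $\cC_v$-tiling for large $v$. The translates of its rulers cover each pair of $\mathbb{Z}_v$ with cyclic distance in $U$ exactly once, and cover no other pair. In the first case these are all pairs. In the second case the remaining pairs are covered exactly once by the cosets of $H$. Either way we obtain a cyclic $S(2,k,v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{codes}]
A code has at most $\lfloor N/r\rfloor=\lfloor\frac{v-1}{k(k-1)}\rfloor$ rulers. Delete $N-r\lfloor N/r\rfloor$ lengths from $[N]$ to obtain a set $U$. By Observation~\ref{uniform} and Lemma~\ref{frac_lemma}, the bound is attained if $k$ is even, if $v$ is odd, or if $U$ has even sum. Whenever at least one length is deleted, we can choose the deleted lengths to make the sum even.

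It remains to consider odd $k$ and even $v$ with $r\mid N$, that is, $v=2N+2\equiv 2\pmod{k(k-1)}$, when $[N]$ has odd sum. The last condition means $N\equiv 1,2\pmod 4$, or equivalently $v\equiv 4,6\pmod 8$. In this case $[N]$ is not admissible and has no $\cC_v$-tiling, so the bound is not attained. Deleting $r$ lengths with odd sum leaves an admissible set, and its tiling is a code with $N/r-1$ rulers.
\end{proof}

\section{Final remarks}\label{sec:remark}
\noindent 1. Our results concern large parameters only, and the thresholds given by the proofs are far beyond the reach of computer search. In particular, we do not decide whether a perfect difference family with blocks of size $5$ exists for every even $t\geq 6$.

\medskip

\noindent 2. For $k\geq 6$, no set occupying almost all of $[N]$ has an $\cR_N$-tiling. To see this, give the length $d$ the weight $\cos(3\pi d/2N)$, as in the classical Fourier bounds for difference bases. Since $|\sum_j e^{\mathrm{i}\zeta x_j}|^2\geq 0$ for every real $\zeta$, the lengths of any $k$-ruler have average weight at least $-1/(k-1)$. The average over $[N]$ tends to $-2/(3\pi)$, which lies between $-1/4$ and $-1/5$. What is the asymptotic minimum scope of a difference triangle set with $t$ rulers of $6$ marks? Linear programming lower bounds were given by Shearer~\cite{Shearer}.

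\medskip

\noindent 3. Theorem~\ref{main} applies to $U=[N]\setminus[\lambda N]$ for all sufficiently small $\lambda$, subject to admissibility. The average length argument from Section~\ref{sec:intro} shows that $\lambda$ cannot exceed $1/41+o(1)$. What is the largest possible $\lambda$?

\begin{thebibliography}{99}
\bibitem{AB} R.~J.~R. Abel and M.~Buratti. Difference families. In \emph{Handbook of Combinatorial Designs}, second edition. Chapman \& Hall/CRC, 2007.
\bibitem{BKLO} B.~Barber, D.~K\"uhn, A.~Lo, and D.~Osthus. Edge-decompositions of graphs with high minimum degree. \emph{Adv. Math.}, 288:337--385, 2016.
\bibitem{Bermond} J.-C. Bermond. Graceful graphs, radio antennae and French windmills. In \emph{Graph Theory and Combinatorics}, pages 18--37. Pitman, 1979.
\bibitem{BKT} J.-C. Bermond, A.~Kotzig, and J.~Turgeon. On a combinatorial problem of antennas in radioastronomy. In \emph{Combinatorics (Keszthely, 1976)}, pages 135--149. North-Holland, 1978.
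\bibitem{BBR} F.~Biraud, E.~J. Blum, and J.~C. Ribes. On optimum synthetic linear arrays with application to radioastronomy. \emph{IEEE Trans. Antennas Propag.}, 22:108--109, 1974.
\bibitem{CSW} F.~R.~K. Chung, J.~A. Salehi, and V.~K. Wei. Optical orthogonal codes: design, analysis and applications. \emph{IEEE Trans. Inform. Theory}, 35:595--604, 1989.
\bibitem{GMS} G.~Ge, Y.~Miao, and X.~Sun. Perfect difference families, perfect difference matrices, and related combinatorial structures. \emph{J. Combin. Des.}, 18:415--449, 2010.
\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo, and D.~Osthus. The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$. \emph{Mem. Amer. Math. Soc.}, 284, 2023.
\bibitem{Kahn} J.~Kahn. A linear programming perspective on the Frankl--R\"odl--Pippenger theorem. \emph{Random Structures Algorithms}, 8:149--157, 1996.
\bibitem{Klove} T.~Kl\o ve. Bounds on the size of optimal difference triangle sets. \emph{IEEE Trans. Inform. Theory}, 34:355--361, 1988.
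\bibitem{KT} A.~Kotzig and J.~Turgeon. Perfect systems of difference sets and additive sequences of permutations. \emph{Congr. Numer.}, 24:629--636, 1979.
\bibitem{Laufer} P.~J. Laufer. Regular perfect systems of difference sets of size 4 and extremal systems of size 3. \emph{Ann. Discrete Math.}, 12:193--201, 1982.
\bibitem{LFWZ} H.~Liu, T.~Feng, X.~Wang, and M.~Zhang. Perfect difference families, perfect systems of difference sets and their applications. Preprint, 2025.
\bibitem{Mathon} R.~Mathon. Constructions for cyclic Steiner 2-designs. \emph{Ann. Discrete Math.}, 34:353--362, 1987.
\bibitem{Montgomery} R.~Montgomery. Spanning trees in random graphs. \emph{Adv. Math.}, 356:106793, 2019.
\bibitem{MP} A.~M\"uyesser and A.~Pokrovskiy. A random Hall--Paige conjecture. \emph{Invent. Math.}, 240, 2025.
\bibitem{NSZ} J.~Nie, E.~Surya, and J.~Zeng. On asymptotic packing of convex geometric and ordered graphs. arXiv preprint, 2022.
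\bibitem{Peltesohn} R.~Peltesohn. Eine L\"osung der beiden Heffterschen Differenzenprobleme. \emph{Compositio Math.}, 6:251--257, 1939.
\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski, and E.~Szemer\'edi. A Dirac-type theorem for 3-uniform hypergraphs. \emph{Combin. Probab. Comput.}, 15:229--251, 2006.
\bibitem{Shearer} J.~B. Shearer. Improved LP lower bounds for difference triangle sets. \emph{Electron. J. Combin.}, 6:R31, 1999.
\bibitem{Skolem} T.~Skolem. On certain distributions of integers in pairs with given differences. \emph{Math. Scand.}, 5:57--68, 1957.
\bibitem{Wilson} R.~M. Wilson. Cyclotomy and difference families in elementary abelian groups. \emph{J. Number Theory}, 4:17--47, 1972.
\bibitem{ZFW} M.~Zhang, T.~Feng, and X.~Wang. The existence of cyclic $(v,4,1)$-designs. \emph{Des. Codes Cryptogr.}, 90:1611--1628, 2022.
\end{thebibliography}

\end{document}
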